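\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{question}[theorem]{\bf Question}

\newcommand{\M}{\mathbf{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Snf}{S_{\rm nf}}

\title{Deformations of Ultraproducts of von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the modular automorphism group is the only deformation of an ultraproduct factor. Let $\M$ be an Ocneanu ultraproduct which is a factor of type II$_1$ or III$_\lambda$ $(0<\lambda\le 1)$. Then $\M$ has property (T) along sequences, up to its modular group: any sequence of $\M$-bimodules which converges to the identity bimodule eventually contains direct integrals of the bimodules ${}_{\sigma_t}L^2(\M)$. The bimodules need not come from the coordinates, and the coordinates may be injective. We obtain the following consequences.
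(1) Every continuous flow on $\M$ is a cocycle perturbation of $(\sigma_{ct}^{\varphi})_{t\in\mathbb R}$ for some $c\in\mathbb R$. In particular, every continuous flow on $R^{\omega}$ is inner.
(2) The ultrapower of a flow on a $\sigma$-finite factor of one of these types is continuous if and only if the flow is a cocycle perturbation of a rescaled modular group. This is the converse of a theorem of Ando and Haagerup.
(3) A sequence of normal unital completely positive maps on $\M$ which converges pointwise to the identity is uniformly approximated by averages of modular automorphisms.
(4) No ultraproduct factor of type II$_1$ embeds into a tracial von Neumann algebra with a Cartan subalgebra.
\end{abstract}

\tableofcontents

\section{Introduction}
The aim of this paper is to determine in which ways an ultraproduct of von Neumann algebras can be deformed. We begin with the background of the problem.

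Since the work of Connes \cite{C76} and Ocneanu \cite{Oc}, actions of discrete groups on a factor $M$ have been studied through their extensions to the ultrapower $M^{\omega}$. For continuous groups there is an immediate difficulty. If $\alpha$ is a flow on $M$, then $t\mapsto\alpha_t^{\omega}$ is usually discontinuous, and one has to pass to a subalgebra of equicontinuous sequences, as in Masuda--Tomatsu's classification of Rohlin flows \cite{MT}. There is one exception. Extending results of Golodets and Raynaud, Ando and Haagerup \cite[Theorem 4.1]{AH} proved that
\[(\sigma_t^{\varphi_n})^{\omega}=\sigma_t^{(\varphi_n)^{\omega}},\qquad t\in\mathbb R,\]
on every Ocneanu ultraproduct $(M_n,\varphi_n)^{\omega}$; as they note, a version of this is also due to Kirchberg. Thus the modular group stays continuous. Much of the later use of ultraproducts in type III theory rests on this fact, and one would like to know whether anything else behaves in the same way.

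\begin{question}\label{q}
Does an ultraproduct factor carry a continuous flow which is not a cocycle perturbation of a rescaled modular group? More generally, which deformations of the identity by completely positive maps or by bimodules does it admit?
\end{question}

The question is not only about ultraproducts of flows. An automorphism of $M^{\omega}$ need not be given by a sequence of automorphisms of $M$, so the usual reindexing arguments do not apply to it.

Several indecomposability results for tracial ultrapowers point to a negative answer. By arguments of Popa \cite{Po83}, they have no Cartan subalgebras and no nontrivial tensor product, crossed product or amalgamated free product decompositions; see also \cite{FGL}. Recently, free products and tensor products of ultrapowers were shown to remember their components \cite{WW,UF}, and Ma \cite{Ma} showed that ultraproduct II$_1$ factors do not embed into group von Neumann algebras. Each of these results concerns a particular construction. We prove a rigidity theorem which applies to all sequences of bimodules, and which includes type III.

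For $\theta\in{\rm Aut}(M)$, let ${}_{\theta}L^2(M)$ be the standard bimodule with the left action twisted by $\theta$. We call a bimodule {\it modular} if it is a direct sum of bimodules $\int_{\mathbb R}^{\oplus}{}_{\sigma_t^{\varphi}}L^2(M)\,d\mu(t)$. If $M$ is finite, these are just the multiples of $L^2(M)$.

\begin{theorem}\label{thm:main}
Let $\M=(M_n,\varphi_n)^{\omega}$ be a factor of type {\rm II}$_1$ or {\rm III}$_\lambda$ $(0<\lambda\le1)$, and let $\varphi$ be a normal faithful state on $\M$. Let $(H_k)_{k=1}^{\infty}$ be $\M$-bimodules, and let $\eta_k\in H_k$ satisfy
\begin{equation}\label{eq:def}
\lim_{k\to\infty}\ip{x\eta_ky}{\eta_k}=\ip{x\xi_{\varphi}y}{\xi_{\varphi}},\qquad x,y\in\M.
\end{equation}
Then there are modular sub-bimodules $H_k'\subset H_k$ with $\dist(\eta_k,H_k')\to0$.
\end{theorem}

The theorem applies to matrix ultraproducts, and to $M^{\omega}$ for every $\sigma$-finite factor $M$ of one of the listed types (see \cite[Theorem 6.11]{AH}). In the II$_1$ case, the same statement for nets would be property (T) of Connes and Jones \cite{CJ}. Along sequences it holds even for the ultrapower $R^{\omega}$ of the hyperfinite II$_1$ factor. In particular, an ultraproduct II$_1$ factor is rigid in the sense of Popa \cite{Po06} with respect to every one-parameter deformation of every tracial algebra containing it.

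We now describe the sections, together with the earlier ideas which they use.

In $\S$\ref{sec:back} we collect the facts we need about ultraproducts. In the III$_1$ case we use two substantial results: the strict homogeneity of the state space, found in \cite{AH}, and the solution of Connes' bicentralizer problem by Houdayer and Marrakchi \cite{HM}.

In $\S$\ref{sec:finite} we prove the II$_1$ case (Theorem \ref{thm:finite}). It rests on a uniform boundedness principle for commuting unitaries (Proposition \ref{prop:five}), in the spirit of the Bergman property \cite{Be,Cor}. Unitary groups of all II$_1$ factors have that property \cite{Do}, but here it is essential that the word length is bounded by a universal constant. Uncountable commuting families were used as a source of rigidity in free products in \cite{BDIP}, and a conjugacy property for Haar unitaries appears in \cite{UF}. The same principle shows that ultraproduct II$_1$ factors do not embed into algebras with a Cartan subalgebra (Theorem \ref{thm:cartan}). This extends the non-embedding into group algebras in \cite{Ma}, and answers \cite[Problem 6]{KE}.

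In $\S$\ref{sec:cont} we show that a vector which almost commutes with all unitaries almost commuting with $\varphi$ generates a modular bimodule (Theorem \ref{thm:structure}). This step is a bimodule counterpart of the relative bicentralizer theorem, conjectured by Marrakchi \cite{Mar} and proved in \cite{OAI,Zh}; for automorphisms, compare Isono \cite{Is}. We give a direct proof which needs only the absolute case. It uses the bicentralizer flow of \cite{AHHM} and a smoothing argument.

In $\S$\ref{sec:III} we prove Theorem \ref{thm:main}. The II$_1$ case only controls the centralizer of one state at a time. We use strict homogeneity to pass from there to unitaries which almost commute with the state.

In $\S$\ref{sec:flows} we answer Question \ref{q} for automorphisms, flows and completely positive maps (Theorem \ref{thm:flow} and Corollaries \ref{cor:converse}, \ref{cor:ucp}).

Our method needs the non-separability of ultraproducts. In particular, it does not decide whether every II$_1$ factor with separable predual embeds into a group factor \cite[Remark 1.1]{CDI}.

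\section{Backgrounds and Notations}\label{sec:back}
We fix a free ultrafilter $\omega$ on $\mathbb N$. For a $\sigma$-finite von Neumann algebra $M$, we write $\Snf(M)$ for the set of normal faithful states, $\U(M)$ for the unitary group, and $M_{\varphi}$ for the centralizer of $\varphi$. Subalgebras are unital unless stated otherwise, and {\it separable} means having separable predual. A {\it flow} is a one-parameter automorphism group which is pointwise $\sigma$-weakly continuous.

\subsection{Bimodules}
An $M$-bimodule is a Hilbert space $H$ with commuting normal unital representations of $M$ and $M^{\rm op}$. We put $[x,\zeta]=x\zeta-\zeta x$. For unitaries $u,v$ one has
\begin{equation}\label{eq:length}
\|[uv,\zeta]\|\le\|[u,\zeta]\|+\|[v,\zeta]\|,\qquad \|[u^*,\zeta]\|=\|[u,\zeta]\|.
\end{equation}
For a subalgebra $N\subset M$, let $H^N$ be the space of $N$-central vectors. By the mean ergodic theorem, the projection onto $H^N$ belongs to the strongly closed convex hull of the operators $\zeta\mapsto u\zeta u^*$, $u\in\U(N)$.

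The standard form $L^2(M)$ is a bimodule by $\zeta x=Jx^*J\zeta$. A normal state $\psi$ is implemented by a unique vector $\xi_{\psi}$ in the positive cone. One has $\xi_{u\psi u^*}=u\xi_{\psi}u^*$ and
\begin{equation}\label{eq:PS}
\|\xi_{\varphi}-\xi_{\psi}\|^2\le\|\varphi-\psi\|\le2\|\xi_{\varphi}-\xi_{\psi}\|.
\end{equation}
Fix $\varphi\in\Snf(M)$ and put $D=\log\Delta_{\varphi}$, so that $\xi_{\varphi}x=e^{D/2}x\xi_{\varphi}$. For $s\in\mathbb R$, let
\[M(s)=\{v\in M;\ \sigma_t^{\varphi}(v)=e^{ist}v\ \ (t\in\mathbb R)\}=\{v\in M;\ \xi_{\varphi}v=e^{s/2}v\xi_{\varphi}\}.\]

\begin{definition}
Let $V_s=e^{isT}$ be a strongly continuous unitary group on a Hilbert space $K$, and put $U=\exp(iT\otimes D)$. We denote by $\mathcal L_V$ the space $K\otimes L^2(M)$, with the usual right action on the second leg and with the left action $x\mapsto U(1\otimes x)U^*$.
\end{definition}
Decomposing $K$ into cyclic subspaces, we see that the $\mathcal L_V$ are precisely the modular bimodules. By Connes' cocycle theorem, this class does not depend on $\varphi$. If $\mu_{\zeta}$ is the spectral measure of $T$ at $\zeta\in K$, then
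\begin{equation}\label{eq:coef}
\ip{x(\zeta\otimes\xi_{\varphi})y}{\zeta\otimes\xi_{\varphi}}=\int_{\mathbb R}\ip{\sigma_t^{\varphi}(x)\xi_{\varphi}y}{\xi_{\varphi}}\,d\mu_{\zeta}(t).
\end{equation}

\subsection{Ultraproducts and Their Centralizers}
Let $\M=(M_n,\varphi_n)^{\omega}$, where $\varphi_n\in\Snf(M_n)$. We use the following description \cite[Proposition 3.15, Theorem 3.18 and Corollary 3.27]{AH}. Bounded sequences $(x_n)_n$, $x_n\in M_n$, act coordinatewise from both sides on the Hilbert space ultraproduct $H_{\omega}=(L^2(M_n))_{\omega}$. The left operators $(x_n)_{\omega}$ generate the Groh--Raynaud ultraproduct $\prod^{\omega}M_n$. Let $p$ be the support of the state given by $(\xi_{\varphi_n})_{\omega}$. Then
\[\M=p\Big(\prod\nolimits^{\omega}M_n\Big)p,\qquad L^2(\M)=pH_{\omega}p.\]
Every contraction in $\M$ has the form $(x_n)_{\omega}p$, where $\|x_n\|\le1$ and $(x_n)_{\omega}$ commutes with $p$.

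The coordinates $M_n$ enter our proofs only through the following diagonal argument.

\begin{lemma}\label{lem:diag}
Let $\varphi,\psi\in\Snf(\M)$ and $\alpha,\beta\in L^2(\M)$. Suppose that $u_j\in\U(\M)$ satisfy $\|u_j\xi_{\varphi}-\xi_{\psi}u_j\|\to0$ and $\|u_j\alpha-\beta u_j\|\to r$. Then there is $u\in\U(\M)$ with $u\xi_{\varphi}=\xi_{\psi}u$ and $\|u\alpha-\beta u\|=r$.
\end{lemma}
\begin{proof}
Represent the four vectors by bounded sequences, and $u_j$ by contractions $(u_{j,n})_n$. Each of the numbers
\[\|u_j\xi_{\varphi}\|,\qquad\|u_j\xi_{\varphi}-\xi_{\psi}u_j\|,\qquad\|u_j\alpha-\beta u_j\|\]
is the limit along $\omega$ of the corresponding numbers in the coordinates. Let $A_j\in\omega$ be the set of $n\ge j$ at which all three are within $1/j$ of their limits. Let $j(n)$ be the largest $j$ with $n\in A_j$, or $1$ if there is none. Then $j(n)\to\infty$ along $\omega$. So the contraction $X=(u_{j(n),n})_{\omega}$ satisfies
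\[\|X\xi_{\varphi}\|=1,\qquad X\xi_{\varphi}=\xi_{\psi}X,\qquad\|X\alpha-\beta X\|=r.\]
The second equality gives $p^{\perp}X\xi_{\varphi}=0$ and $\xi_{\psi}Xp^{\perp}=0$. Since $\varphi$ and $\psi$ are faithful, $X$ commutes with $p$. Put $u=Xp\in\M$. Then $\varphi(u^*u)=\psi(uu^*)=1$, so $u$ is a unitary with the required properties.
\end{proof}

The {\it bicentralizer} of $\varphi\in\Snf(M)$ is the set of $x\in M$ such that $\|(u_jx-xu_j)\xi_{\varphi}\|\to0$ for every sequence of unitaries with $\|u_j\varphi-\varphi u_j\|\to0$ (see \cite[$\S$1]{Ha}).

\begin{theorem}[Houdayer--Marrakchi {\cite[Theorem C]{HM}}]\label{thm:HM}
The bicentralizer of a normal faithful state on a factor of type {\rm III}$_1$ is $\mathbb C1$.
\end{theorem}

For the rest of the paper, $\M$ is an Ocneanu ultraproduct which is a factor of type II$_1$ or III$_\lambda$ $(0<\lambda\le1)$. We define {\it admissible} states and a group $\Gamma\subset\mathbb R$ as follows.
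\begin{itemize}
\item In type II$_1$, the admissible state is the trace, and $\Gamma=\{0\}$.
\item In type III$_\lambda$ $(0<\lambda<1)$, $\varphi\in\Snf(\M)$ is admissible if $\sigma^{\varphi}_{2\pi/\log\lambda}={\rm id}$, and $\Gamma=(\log\lambda)\mathbb Z$.
\item In type III$_1$, every $\varphi\in\Snf(\M)$ is admissible, and $\Gamma=\mathbb R$.
\end{itemize}
In the second case, admissible states exist, their centralizers are irreducible II$_1$ subfactors, and $\M(s)\neq\{0\}$ for $s\in\Gamma$ \cite[Th\'eor\`emes 3.4.1 and 4.2.6]{C73}. In the first two cases the spaces $\M(s)\xi_{\varphi}$, $s\in\Gamma$, span a dense subspace of $L^2(\M)$.

\begin{proposition}\label{prop:basic}
Let $\varphi$ be admissible and $P=\M_{\varphi}$.
\begin{itemize}
\item[{\rm(1)}] If $\M$ is of type {\rm III}$_1$, all normal faithful states on $\M$ are unitarily equivalent.
\item[{\rm(2)}] $P$ is a {\rm II}$_1$ factor, and $P'\cap\M=\mathbb C$.
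\item[{\rm(3)}] Any two Haar unitaries of $P$ are unitarily conjugate in $P$.
\item[{\rm(4)}] For $s\in\Gamma$ there are finitely many partial isometries $v_r\in\M(s)$ with $\sum_rv_rv_r^*=1$. If $\M$ is of type {\rm III}$_1$ and $s\ge0$, one partial isometry suffices.
\end{itemize}
\end{proposition}
\begin{proof}
(1) For ultrapowers this is \cite[Theorem 4.20]{AH}. In general it follows from Connes--St\o rmer transitivity (\cite{CS}, \cite[Theorem 4.17]{AH}), from (\ref{eq:PS}), and from Lemma \ref{lem:diag} with $\alpha=\beta=0$.

(2) Only type III$_1$ remains. By (1) and \cite[Proposition 4.24]{AH}, $P$ is a II$_1$ factor. Let $x\in P'\cap\M$, and let $u_j$ be unitaries with $\|u_j\varphi-\varphi u_j\|\to0$. Apply Lemma \ref{lem:diag} with $\psi=\varphi$ and $\alpha=\beta=x\xi_{\varphi}$. It shows that every limit point of $\|[u_j,x\xi_{\varphi}]\|$ equals $\|[u,x\xi_{\varphi}]\|$ for some $u\in\U(P)$, and so is $0$. Hence $x$ is in the bicentralizer, and Theorem \ref{thm:HM} applies.

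(3) Two Haar unitaries $a,b$ in a II$_1$ factor are approximately unitarily equivalent. Apply Lemma \ref{lem:diag} with $\psi=\varphi$, $\alpha=a\xi_{\varphi}$, $\beta=b\xi_{\varphi}$ and $r=0$.

(4) Let $\M$ be of type III$_1$ and $s>0$. We argue as in \cite[Proposition 4.22]{AH}. Choose a projection $q\in P$ with $\varphi(q)=e^{-s}$. Since $q$ is equivalent to $1$, (1) gives an isometry $w$ with $ww^*=q$ and $w\varphi w^*=e^{s}q\varphi q$. Then $w\xi_{\varphi}=e^{s/2}\xi_{\varphi}w$. Thus $w\in\M(-s)$, and $v=w^*\in\M(s)$ satisfies $vv^*=1$.

In all cases, $\M(s)$ now contains a nonzero partial isometry $v$ for every $s\in\Gamma$. Cutting it by a projection in $P$, we may assume that $vv^*\in P$ has trace $1/m$. Take $v_r=u_rv$ for suitable $u_1,\dots,u_m\in\U(P)$.
\end{proof}

\section{Deformations of Type II$_1$ Ultraproducts}\label{sec:finite}
In this section $(P,\tau)$ is a II$_1$ factor in which any two Haar unitaries are unitarily conjugate. By Proposition \ref{prop:basic}, this covers ultraproducts of type II$_1$ as well as the centralizers of admissible states.

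\subsection{Sequences of Almost Central Vectors}
\begin{theorem}\label{thm:finite}
Let $(H_k)_{k=1}^{\infty}$ be $P$-bimodules, and let $\eta_k\in H_k$ satisfy $\|[x,\eta_k]\|\to0$ for every $x\in P$. Then $\dist(\eta_k,H_k^P)\to0$.
\end{theorem}

We first prove the uniform boundedness principle.

\begin{proposition}\label{prop:five}
Let $X_1\subset X_2\subset\cdots$ be subsets of $\U(P)$ with $X_m^*=X_m$ and $\bigcup_mX_m=\U(P)$. Let $(h_j)_{j=1}^{\infty}$ be mutually commuting unitaries in $P$. Then there is $m$ such that every $h_j$ is a product of five elements of $X_m$.
\end{proposition}
\begin{proof}
A separable diffuse abelian subalgebra of $P$ is generated by a Haar unitary. Hence every trace-preserving isomorphism between two such subalgebras is implemented by a unitary of $P$.

\textbf{Step 1}. For every separable abelian subalgebra $A\subset P$ there is a Haar unitary which commutes with $A$ and is independent of $A$.

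Enlarging $A$, we may assume that it is diffuse. Then $A$ contains two independent diffuse subalgebras $A_1,A_2$. Choose $u\in\U(P)$ with $uA_1u^*=A$, and take a Haar unitary in $uA_2u^*$.

\textbf{Step 2}. By Step 1 and transfinite induction, $P$ contains a family of $\aleph_1$ commuting independent Haar unitaries. Some $X_{m_0}$ contains infinitely many of them, say $a_1,a_2,\dots$.

\textbf{Step 3}. By Step 1, choose Haar unitaries $b_1,b_2,\dots$ such that $b_j$ commutes with, and is independent of, the algebra generated by $b_1,\dots,b_{j-1}$ and all the $h_i$. Both $(b_j)_j$ and $(b_jh_j)_j$ are sequences of commuting independent Haar unitaries. So there are $y,z\in\U(P)$ with $b_j=ya_jy^*$ and $b_jh_j=za_jz^*$ for all $j$. Therefore
\[h_j=y\cdot a_j^*\cdot(y^*z)\cdot a_j\cdot z^*,\qquad j\in\mathbb N.\]
Choose $m\ge m_0$ with $y,z,y^*z\in X_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
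Suppose not. Passing to a subsequence, we may assume $\dist(\eta_k,H_k^P)\ge c>0$ for all $k$. We construct $k_1<k_2<\cdots$, mutually commuting finite-dimensional subfactors $B_j\subset P$, and $h_j\in\U(B_j)$, such that
\begin{equation}\label{eq:bad}
\|[h_j,\eta_{k_j}]\|>c/2.
\end{equation}
Let $B$ be the subfactor generated by $B_1,\dots,B_{j-1}$, and put $N=B'\cap P$. On $H_k$, the projections $Q_B$ and $Q_N$ onto $H_k^B$ and $H_k^N$ commute, and their product is the projection onto $H_k^P$. Hence
\[c\le\|\eta_k-Q_B\eta_k\|+\|\eta_k-Q_N\eta_k\|.\]
The first term tends to $0$, because $Q_B$ is the average over a finite group of unitaries generating $B$. Choose $k_j>k_{j-1}$ for which it is less than $c/2$. Then the second term exceeds $c/2$, so $\|[h,\eta_{k_j}]\|>c/2$ for some $h\in\U(N)$. By the spectral theorem, $h$ is a strong$^*$ limit of unitaries each of which lies in a finite-dimensional subfactor of $N$. This gives $B_j$ and $h_j$.

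Now put
\[X_m=\{u\in\U(P);\ \|[u,\eta_k]\|\le c/10\ \text{ for all }k\ge m\}.\]
By Proposition \ref{prop:five} and (\ref{eq:length}), there is $m$ such that $\|[h_j,\eta_k]\|\le c/2$ for all $j$ and all $k\ge m$. This contradicts (\ref{eq:bad}).
\end{proof}

\subsection{Embeddings into Algebras with a Cartan Subalgebra}
The result of this subsection is not used later. A maximal abelian subalgebra $A\subset N$ is a {\it Cartan subalgebra} if the group $G=\{v\in\U(N);\ vAv^*=A\}$ generates $N$.

\begin{theorem}\label{thm:cartan}
Let $N$ be a von Neumann algebra, of any size, with a normal faithful tracial state $\tau$ and a Cartan subalgebra $A$. Then $P$ does not embed into any corner of $N$.
\end{theorem}

For $x\in N$, put ${\rm ht}(x)=\sup_{v\in G}|\tau(v^*x)|$.

\begin{lemma}\label{lem:height}
Let $B\subset N$ be a possibly non-unital copy of $M_n(\mathbb C)$. Then there is $h\in\U(B)$ with ${\rm ht}(h)^4\le4/n$.
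\end{lemma}
\begin{proof}
Let $E$ be the trace-preserving expectation onto $A$. For $v\in G$, the element $v^*E(v)$ commutes with $A$, so it lies in $A$. This gives the familiar fact that $E(v)=ve$ for a projection $e\in A$.

Choose a maximal family $(w_i)_i$ of nonzero elements of the form $ve$, with $v\in G$ and $e\in A$ a projection, such that $E(w_i^*w_j)=0$ for $i\ne j$. Write $x_i=E(w_i^*x)$ for $x\in N$. Bessel's inequality reads $\sum_i|x_i|^2\le E(x^*x)$.

Let $v\in G$. By the fact above, $f_i=|v_i|^2$ is a projection and $vf_i=w_iv_i$. The $f_i$ are orthogonal by Bessel's inequality. Their sum is $1$, since otherwise $v(1-\sum_if_i)$ could be added to the family. As $f_iE(v^*x)=v_i^*x_i$, we get $|E(v^*x)|^4=\sum_if_i|x_i|^4$. Consequently
\begin{equation}\label{eq:ht}
{\rm ht}(x)^4\le\sum_i\tau(|x_i|^4).
\end{equation}

Let $h$ be Haar distributed in $\U(B)$, with matrix entries $h(a,b)$. Let $\ell={\rm Tr}(\rho\,\cdot)$ be a functional on $B$ of norm at most $1$, and let $s_a$ be the singular values of $\rho$. Put $S=\sum_as_a^2\le1$. Then $\ell(h)$ has the same distribution as $\sum_as_az_ah(a,a)$, where the $z_a$ are uniform phases, independent of each other and of $h$. Hence $\mathbb E|\ell(h)|^2=S/n$, and
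\[\mathbb E|\ell(h)|^4\le2\,\mathbb E\Big(\sum_as_a^2|h(a,a)|^2\Big)^2\le2S^2\,\mathbb E|h(1,1)|^4\le\frac{4S^2}{n^2}\le\frac4n\,\mathbb E|\ell(h)|^2.\]
Apply this to $\ell(h)=\chi(h_i)$ for every character $\chi$ of $A$. We obtain $\mathbb E|h_i|^4\le\frac4n\mathbb E|h_i|^2$ in $A$. Only countably many of the maps $h\mapsto h_i$ are nonzero on $B$. By Bessel's inequality, $\mathbb E\sum_i\tau(|h_i|^4)\le4/n$, and (\ref{eq:ht}) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
Suppose that $P\subset qNq$ with unit $q\neq0$. Let $X_m$ be the set of $u\in\U(P)$ for which there is a contraction $x=\sum_lc_lv_l$, a finite sum with $v_l\in G$ and $\sum_l|c_l|\le m$, such that $\|u-x\|_2\le\|q\|_2/10$. By Kaplansky's density theorem, $\bigcup_mX_m=\U(P)$.

Choose mutually commuting copies of $M_j(\mathbb C)$ in $P$, $j\in\mathbb N$. Lemma \ref{lem:height} gives commuting unitaries $h_j\in P$ with ${\rm ht}(h_j)\to0$. By Proposition \ref{prop:five}, there is $m$ such that for each $j$ we can find $x=\sum_lc_lv_l$ with $\sum_l|c_l|\le m^5$ and $\|h_j-x\|_2\le\|q\|_2/2$. Then
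\[\tau(q)/2\le|\tau(x^*h_j)|\le m^5\,{\rm ht}(h_j),\]
which is impossible for large $j$.
\end{proof}

\begin{corollary}
The von Neumann algebra generated by the ultraproduct of the groups of permutation matrices in $(M_n(\mathbb C),{\rm tr})^{\omega}$ contains no ultraproduct {\rm II}$_1$ factor.
\end{corollary}
\begin{proof}
These permutations normalize the ultraproduct of the diagonal algebras, which is maximal abelian. Apply Theorem \ref{thm:cartan} to the algebra generated by both.
\end{proof}
Every group von Neumann algebra is contained in the crossed product of a Bernoulli action with diffuse base. So Theorem \ref{thm:cartan} also recovers the non-embedding of ultraproducts into group algebras proved in \cite{Ma}.

\section{Continuous Vectors and Modular Bimodules}\label{sec:cont}
In type III$_1$, a vector commuting with the centralizer need not generate a modular bimodule. The right condition is the following.

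\begin{definition}
Let $\psi\in\Snf(\M)$, let $N\subset\M$ be a von Neumann subalgebra, and let $H$ be an $\M$-bimodule. For $\zeta\in H$, put
\[c_{\psi,N}(\zeta)=\lim_{\delta\downarrow0}\ \sup\{\|[u,\zeta]\|;\ u\in\U(N),\ \|[u,\xi_{\psi}]\|\le\delta\}.\]
Define $c'_{\psi,N}(\zeta)$ in the same way, with projections in place of unitaries. We write $c_{\psi}=c_{\psi,\M}$, and call $\zeta$ {\it $\psi$-continuous} if $c_{\psi}(\zeta)=0$.
\end{definition}
These are seminorms bounded by $2\|\cdot\|$, and $2c'_{\psi,N}\le c_{\psi,N}$. The $\psi$-continuous vectors form a closed subspace of $H^{\M_{\psi}}$.

\begin{theorem}\label{thm:structure}
Let $\varphi$ be admissible, $P=\M_{\varphi}$, and let $H$ be an $\M$-bimodule. Let $K$ be the space of $\varphi$-continuous vectors if $\M$ is of type {\rm III}$_1$, and $K=H^P$ otherwise. Then there are a strongly continuous unitary group $V$ on $K$ and an isometric bimodule map $W\colon\mathcal L_V\to H$ with $W(\zeta\otimes\xi_{\varphi})=\zeta$ for all $\zeta\in K$.
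\end{theorem}
We keep the notation of the theorem in this section, and write $\xi=\xi_{\varphi}$.

\subsection{Approximation Lemmas}
The first part of the next lemma goes back to de Leeuw and Glicksberg \cite{dLG}. The second is Connes' spectral projection argument \cite{C76}.

\begin{lemma}\label{lem:semi}
Let $\psi\in\Snf(\M)$, $N\subset\M$ and $\zeta\in H$.
\begin{itemize}
\item[{\rm(1)}] $\dist(\zeta,\ker c_{\psi,N})\le c_{\psi,N}(\zeta)$.
\item[{\rm(2)}] If $y_j\in N$ are contractions with $\|[y_j,\xi_{\psi}]\|\to0$, then $\limsup_j\|[y_j,\zeta]\|\le4c'_{\psi,N}(\zeta)$. In particular, $c_{\psi,N}\le4c'_{\psi,N}$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $C_{\delta}$ be the closed convex hull of the vectors $u\zeta u^*$ with $u\in\U(N)$ and $\|[u,\xi_{\psi}]\|\le\delta$. Let $\zeta_0$ be the element of minimal norm in $C=\bigcap_{\delta>0}C_{\delta}$. Then $\|\zeta_0-\zeta\|\le c_{\psi,N}(\zeta)$.

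Suppose that $u_j\in\U(N)$ and $\|[u_j,\xi_{\psi}]\|\le\delta_j$, where $0<\delta_j\to0$. By (\ref{eq:length}), $u_j\zeta_0u_j^*\in C_{2\delta_j}$. So every weak cluster point of this sequence lies in $C$ and has norm at most $\|\zeta_0\|$, hence equals $\zeta_0$. Thus $u_j\zeta_0u_j^*\to\zeta_0$ weakly, and therefore in norm. This shows $c_{\psi,N}(\zeta_0)=0$.

(2) Since $\|[y^*,\xi_{\psi}]\|=\|[y,\xi_{\psi}]\|$, it suffices to prove the bound $2c'_{\psi,N}(\zeta)$ for self-adjoint contractions. For such a $y$, put $e_s=1_{(s,1]}(y)$, so that $y=-1+\int_{-1}^1e_s\,ds$. Let $\nu$ be the joint spectral measure at $\xi_{\psi}$ of left and right multiplication by $y$. Then
\[\int_{-1}^1\|[e_s,\xi_{\psi}]\|^2\,ds=\int|a-b|\,d\nu(a,b)\le\|[y,\xi_{\psi}]\|.\]
Let $\gamma>c'_{\psi,N}(\zeta)$. Choose $\delta>0$ such that $\|[e,\zeta]\|\le\gamma$ for all projections $e\in N$ with $\|[e,\xi_{\psi}]\|\le\delta$. By Chebyshev's inequality,
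\[\|[y,\zeta]\|\le\int_{-1}^1\|[e_s,\zeta]\|\,ds\le2\gamma+2\delta^{-2}\|\zeta\|\,\|[y,\xi_{\psi}]\|.\qedhere\]
\end{proof}

A continuous vector may have an arbitrarily poor modulus of continuity, whereas the proof of Theorem \ref{thm:structure} needs a linear one. We obtain it for a nearby vector, which is allowed to depend on the elements being tested.

\begin{lemma}\label{lem:smooth}
Let $\zeta\in H$ be a $\varphi$-continuous unit vector and let $\varepsilon>0$. There is $C>0$ with the following property. For every $m$ and all $y_1,\dots,y_m\in\M$, there is $\zeta'\in H^P$ such that
\[\|\zeta'-\zeta\|\le\varepsilon,\qquad\sum_{i=1}^m\|[y_i,\zeta']\|^2\le C\sum_{i=1}^m\|[y_i,\xi]\|^2.\]
\end{lemma}
\begin{proof}
Passing to real and imaginary parts, at the cost of a factor $2$ in $C$, we may assume $y_i=y_i^*$. Put $E=\sum_i\|[y_i,\xi]\|^2$. If $E=0$, then all $y_i$ lie in $P$ and we take $\zeta'=\zeta$. So let $E>0$.

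By continuity there is $\kappa>0$, depending only on $\zeta$ and $\varepsilon$, such that
\[\|[u,\zeta]\|^2\le\varepsilon^2+\kappa\|[u,\xi]\|^2,\qquad u\in\U(\M).\]
On $H\oplus L^2(\M)$ put $\pi(u)\alpha=u\alpha u^*$. Let $\mathcal C$ be the weakly closed convex hull of $\pi(\U(\M))$. It is closed under multiplication. Since $\|[u,\alpha]\|^2=2{\rm Re}\ip{(1-\pi(u))\alpha}{\alpha}$, we have
\begin{equation}\label{eq:affine}
{\rm Re}\ip{(1-S)\zeta}{\zeta}\le\frac{\varepsilon^2}{2}+\kappa\,{\rm Re}\ip{(1-S)\xi}{\xi},\qquad S\in\mathcal C.
\end{equation}
The projection $Q$ onto the $P$-central vectors belongs to $\mathcal C$. The operators $d_i=[y_i,\,\cdot\,]$ are bounded and self-adjoint, and $\pi(e^{\sqrt{-1}\,ty_i})=e^{\sqrt{-1}\,td_i}$. Put $A=\sum_iQd_i^2Q$. For $r>0$,
\[S_n=\frac1m\sum_{i=1}^mQ\cos\Big(\sqrt{2mr/n}\;d_i\Big)Q=Q-\frac rnA+O(n^{-2})\]
belongs to $\mathcal C$. Hence so does $e^{-rA}Q=\lim_nS_n^n$. Take $r=\varepsilon^2/(2\kappa E)$ and $\zeta'=e^{-rA}\zeta\in H^P$. Since $\ip{A\xi}{\xi}=E$, (\ref{eq:affine}) gives
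\[\|\zeta'-\zeta\|^2\le\ip{(1-e^{-rA})\zeta}{\zeta}\le\frac{\varepsilon^2}2+\kappa rE=\varepsilon^2.\]
Moreover, $\sum_i\|[y_i,\zeta']\|^2=\ip{Ae^{-2rA}\zeta}{\zeta}\le1/r=2\kappa\varepsilon^{-2}E$.
\end{proof}

\subsection{The Flow on Central Vectors}
Let $x\in\M$. In the weakly closed convex hull of $\{uxu^*;\ u\in\U(P)\}$, the element $z$ minimizing $\|z\xi\|$ commutes with $P$. By Proposition \ref{prop:basic} (2), it equals $\varphi(x)1$. It follows that
\begin{equation}\label{eq:states}
\ip{x\zeta}{\zeta'}=\ip{\zeta x}{\zeta'}=\varphi(x)\ip{\zeta}{\zeta'},\qquad\zeta,\zeta'\in H^P.
\end{equation}
Hence we can define two isometries $W_{\rm l},W_{\rm r}\colon H^P\otimes L^2(\M)\to H$ by
\[W_{\rm l}(\zeta\otimes x\xi)=x\zeta,\qquad W_{\rm r}(\zeta\otimes\xi x)=\zeta x.\]
The first intertwines the left actions, and the second the right actions. We compare them by means of the bicentralizer flow of \cite{AHHM}, transferred to bimodules.

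\begin{lemma}\label{lem:V}
There is a unitary representation $V$ of the discrete group $\Gamma$ on $H^P$ such that
\begin{equation}\label{eq:V}
w\zeta=e^{-s/2}(V_s\zeta)w,\qquad w\in\M(s),\ \zeta\in H^P.
\end{equation}
If $(v_r)_r\subset\M(s)$ is as in Proposition \ref{prop:basic} {\rm(4)}, then $V_s\zeta=e^{s/2}\sum_rv_r\zeta v_r^*$. In type {\rm III}$_1$, the space $K$ is invariant under $V$, and $V$ is strongly continuous on $K$.
\end{lemma}
\begin{proof}
Define $V_s\zeta$ by the stated formula. Since $v_r^*w\in P$, (\ref{eq:V}) holds. Since $\sum_rv_rv_r^*=1$, a vector $\alpha\in H$ is determined by the vectors $\alpha v_r$. In particular, (\ref{eq:V}) determines $V_s\zeta$.

For $a\in P$ we have $a(V_s\zeta)v_r=e^{s/2}av_r\zeta=(V_s\zeta)av_r$, so $V_s\zeta\in H^P$. Let $(v'_q)_q\subset\M(s')$ be a corresponding family. Applying (\ref{eq:V}) to the products $v_rv_q'$ gives $V_sV_{s'}=V_{s+s'}$, and clearly $V_0=1$. By (\ref{eq:states}),
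\[\|V_s\zeta\|^2=\sum_r\|(V_s\zeta)v_r\|^2=\|\zeta\|^2\sum_re^s\varphi(v_r^*v_r)=\|\zeta\|^2\sum_r\varphi(v_rv_r^*)=\|\zeta\|^2.\]

Now let $\M$ be of type III$_1$ and $\zeta\in K$. Let $u_j$ be unitaries with $\|[u_j,\xi]\|\to0$. Then $[v_q^*u_jv_r,\xi]=e^{-s/2}v_q^*[u_j,\xi]v_r\to0$. By Lemma \ref{lem:semi} (2),
\[[u_j,V_s\zeta]=e^{s/2}\sum_{q,r}v_q[v_q^*u_jv_r,\zeta]v_r^*\to0,\]
so $V_s\zeta\in K$. Next let $s_j\downarrow0$, and choose $w_j\in\M(s_j)$ with $w_jw_j^*=1$. Then $\|[w_j,\xi]\|\to0$. By Lemma \ref{lem:semi} (2) again,
\[\|e^{-s_j/2}V_{s_j}\zeta-\zeta\|=\|(e^{-s_j/2}V_{s_j}\zeta-\zeta)w_j\|=\|[w_j,\zeta]\|\to0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
In type III$_1$ we use the restriction of $V$ to $K$. In the other cases $\Gamma$ is cyclic, and we extend $V$ to a strongly continuous representation of $\mathbb R$ by the spectral theorem. Write $V_s=e^{isT}$ on $K$ and $U=\exp(iT\otimes D)$. It suffices to prove that
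\begin{equation}\label{eq:LRU}
W_{\rm l}=W_{\rm r}U\quad\text{on }K\otimes L^2(\M).
\end{equation}
Indeed, the restriction $W$ of $W_{\rm r}$ then satisfies $xW=WU(1\otimes x)U^*$ for $x\in\M$, so it is a bimodule map on $\mathcal L_V$.

For $w\in\M(s)$, (\ref{eq:V}) says that $W_{\rm l}(\zeta\otimes w\xi)=W_{\rm r}(V_s\zeta\otimes w\xi)$. This proves (\ref{eq:LRU}) unless $\M$ is of type III$_1$.

Assume that $\M$ is of type III$_1$. Let $\zeta\in K$ be a unit vector. Let $x\in\M$ be such that $\|x\xi\|=1$ and the spectral measure $\nu$ of $D$ at $x\xi$ is supported in $[-a,a]$ for some $a\in\mathbb N$. Such vectors $x\xi$ are total in $L^2(\M)$. Fix $\varepsilon>0$, and take $C$ from Lemma \ref{lem:smooth}.

\textbf{Step 1}. We cut $x$ into spectral pieces. For $n\in\mathbb N$ and $|j|\le an$, put
\[s_j=j/n,\qquad f_j(s)=\max(0,1-n|s-s_j|).\]
Each $f_j$ is the Fourier transform of an integrable function, so there is $x_j\in\M$ with $x_j\xi=f_j(D)x\xi$. We have $x=\sum_jx_j$. Choose $(v_{j,r})_r\subset\M(s_j)$ as in Proposition \ref{prop:basic} (4), and put $y_{j,r}=v_{j,r}^*x_j$. Then
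\[[y_{j,r},\xi]=v_{j,r}^*\big(1-e^{(D-s_j)/2}\big)x_j\xi.\]
Since $|1-e^{s/2}|\le|s|$ for $|s|\le1$, and $\sum_jf_j^2\le1$, we get
\begin{equation}\label{eq:small}
\sum_{j,r}\|[y_{j,r},\xi]\|^2=\sum_j\big\|\big(1-e^{(D-s_j)/2}\big)f_j(D)x\xi\big\|^2\le n^{-2}.
\end{equation}

\textbf{Step 2}. We approximate $U$. On the whole space $H^P\otimes L^2(\M)$, define
\[U_n=\sum_{|j|\le an}V_{s_j}\otimes e^{(D-s_j)/2}f_j(D).\]
Then $\|U_n\|\le\sup_s\sum_je^{(s-s_j)/2}f_j(s)\le2$. By the continuity of $s\mapsto V_s\zeta$,
\[\|(U_n-U)(\zeta\otimes x\xi)\|^2=\int_{-a}^a\Big\|\sum_je^{(s-s_j)/2}f_j(s)V_{s_j}\zeta-V_s\zeta\Big\|^2d\nu(s)\to0\]
as $n\to\infty$.

\textbf{Step 3}. For every $\zeta'\in H^P$, the formula for $V_s$ in Lemma \ref{lem:V} gives
\[(W_{\rm l}-W_{\rm r}U_n)(\zeta'\otimes x\xi)=\sum_j\big(x_j\zeta'-e^{-s_j/2}(V_{s_j}\zeta')x_j\big)=\sum_j\sum_rv_{j,r}[y_{j,r},\zeta'].\]
Take $\zeta'$ from Lemma \ref{lem:smooth} for the family $(y_{j,r})_{j,r}$. For fixed $j$, the $v_{j,r}$ have orthogonal ranges. So by the Cauchy--Schwarz inequality and (\ref{eq:small}), the right hand side has norm at most $(2an+1)^{1/2}C^{1/2}/n$. Since $\|\zeta'-\zeta\|\le\varepsilon$,
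\[\|(W_{\rm l}-W_{\rm r}U_n)(\zeta\otimes x\xi)\|\le3\varepsilon+\frac{(2an+1)^{1/2}C^{1/2}}{n}.\]
The constant $C$ does not depend on $n$. Letting $n\to\infty$ and then $\varepsilon\to0$, we obtain (\ref{eq:LRU}).
\end{proof}

\section{Deformations of Type III Ultraproducts}\label{sec:III}
We now prove the following precise form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:precise}
Let $\varphi$ be admissible, and let $(H_k,\eta_k)_{k=1}^{\infty}$ satisfy {\rm(\ref{eq:def})}. Then there are strongly continuous unitary groups $V^{(k)}$ on Hilbert spaces $K_k$, isometric bimodule maps $W_k\colon\mathcal L_{V^{(k)}}\to H_k$, and vectors $\zeta_k\in K_k$, such that
\[\|\eta_k-W_k(\zeta_k\otimes\xi_{\varphi})\|\to0.\]
\end{theorem}

In view of Theorems \ref{thm:finite} and \ref{thm:structure}, what is missing is the passage from central vectors to continuous vectors in type III$_1$.

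\begin{proposition}\label{prop:equi}
Let $\M$ be of type {\rm III}$_1$, $\varphi\in\Snf(\M)$ and $P=\M_{\varphi}$. Let $\eta_k\in H_k^P$ be unit vectors satisfying {\rm(\ref{eq:def})}. Then $c_{\varphi}(\eta_k)\to0$.
\end{proposition}
\begin{proof}
Suppose not. We may assume $c_{\varphi}(\eta_k)\ge c>0$ for all $k$. Put $\varepsilon=c/100$.

By Proposition \ref{prop:basic} (1), every $\psi\in\Snf(\M)$ has the form $y\varphi y^*$ with $y\in\U(\M)$. Put $\eta_k^{\psi}=y\eta_ky^*$. This vector is $\M_{\psi}$-central, and $c_{\psi}(\eta_k^{\psi})=c_{\varphi}(\eta_k)\ge c$. By (\ref{eq:def}),
\begin{equation}\label{eq:transport}
\lim_{k\to\infty}\|\eta_k^{\psi}-\eta_k\|=\|\xi_{\psi}-\xi_{\varphi}\|.
\end{equation}
Thus, for a fixed $\psi$ close to $\varphi$ and for large $k$, the vector $\eta_k$ almost commutes with the whole unit ball of $\M_{\psi}$. We will construct one state for which this fails.

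\textbf{Step 1}. Let $\psi\in\Snf(\M)$, let $B\subset\M_{\psi}$ be a finite-dimensional subfactor, and put $N=B'\cap\M$. We claim that $c'_{\psi,N}(\eta_k^{\psi})\ge c/8$ for every $k$.

Let $\zeta_0$ be the orthogonal projection of $\eta_k^{\psi}$ onto $\ker c_{\psi,N}$. This subspace is invariant under conjugation by $\U(B)$, so $\zeta_0$ is $B$-central. Let $(e_{ab})$ be matrix units of $B$, and let $u_j\in\U(\M)$ satisfy $\|[u_j,\xi_{\psi}]\|\to0$. Write
\[u_j=\sum_{a,b}e_{ab}y_j^{ab},\qquad y_j^{ab}=\sum_de_{da}u_je_{bd}\in N.\]
The $y_j^{ab}$ are contractions, and $\|[y_j^{ab},\xi_{\psi}]\|\to0$ because $B$ commutes with $\xi_{\psi}$. By Lemma \ref{lem:semi} (2), $[y_j^{ab},\zeta_0]\to0$, whence $[u_j,\zeta_0]\to0$. So $c_{\psi}(\zeta_0)=0$, and Lemma \ref{lem:semi} gives
\[c\le c_{\psi}(\eta_k^{\psi})\le2\|\eta_k^{\psi}-\zeta_0\|\le2c_{\psi,N}(\eta_k^{\psi})\le8c'_{\psi,N}(\eta_k^{\psi}).\]

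\textbf{Step 2}. Put $\psi_0=\varphi$ and $B_0=\mathbb C$. We construct states $\psi_j\in\Snf(\M)$, increasing finite-dimensional subfactors $B_j\subset\M_{\psi_j}$, projections $p_j\in B_j$, and $k_1<k_2<\cdots$, such that
\begin{equation}\label{eq:ind}
\|\xi_{\psi_j}-\xi_{\psi_{j-1}}\|<2^{-j}\varepsilon,\qquad\|[p_j,\eta_{k_j}]\|>c/9-2\varepsilon.
\end{equation}
Let $\psi=\psi_{j-1}$ and $B=B_{j-1}$ be given. Since $\|\xi_{\psi}-\xi_{\varphi}\|<\varepsilon$, (\ref{eq:transport}) gives $k_j>k_{j-1}$ with $\|\eta_{k_j}^{\psi}-\eta_{k_j}\|<\varepsilon$. By Step 1, there is a projection $p\in B'\cap\M$ with $\|[p,\eta_{k_j}^{\psi}]\|>c/9$ and with $\|[p,\xi_{\psi}]\|$ as small as we wish. Put
\[\psi_j=\tfrac12(\psi+v\psi v),\qquad v=2p-1.\]
This is a faithful state whose centralizer contains $B$ and $p$. By (\ref{eq:PS}), the first inequality in (\ref{eq:ind}) holds if $\|[p,\xi_{\psi}]\|$ is small enough.

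In the II$_1$ factor $B'\cap\M_{\psi_j}$, approximate $p$ strongly by a projection $p_j$ of rational trace, so closely that $\|[p_j,\eta_{k_j}^{\psi}]\|>c/9$. Then $B$ and $p_j$ lie in a finite-dimensional subfactor $B_j\subset\M_{\psi_j}$, and the second inequality in (\ref{eq:ind}) holds.

\textbf{Step 3}. The states $\psi_j$ converge in norm to a normal state $\psi_{\infty}$ with $\|\xi_{\psi_{\infty}}-\xi_{\varphi}\|\le\varepsilon$. Each $p_j$ commutes with $\psi_i$ for $i\ge j$. Hence it commutes with $\psi_{\infty}$ and with its support $e$. By (\ref{eq:states}),
\[\|e^{\perp}\eta_k\|=\|\eta_ke^{\perp}\|=\|e^{\perp}\xi_{\varphi}\|=\|e^{\perp}(\xi_{\varphi}-\xi_{\psi_{\infty}})\|\le\varepsilon.\]
Let $\chi$ be the state proportional to $\psi_{\infty}+re^{\perp}\varphi e^{\perp}$, where $r>0$ is so small that $\|\xi_{\chi}-\xi_{\varphi}\|\le2\varepsilon$. Then $\chi$ is faithful and $p_je\in\M_{\chi}$ for all $j$. Since $\eta_k^{\chi}$ is $\M_{\chi}$-central,
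\[\|[p_j,\eta_k]\|\le\|[p_je^{\perp},\eta_k]\|+\|[p_je,\eta_k-\eta_k^{\chi}]\|\le2\varepsilon+2\|\eta_k-\eta_k^{\chi}\|.\]
Take $k=k_j$ and let $j\to\infty$. By (\ref{eq:transport}) and (\ref{eq:ind}) we get $c/9\le8\varepsilon$, contrary to the choice of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
By (\ref{eq:def}), $\|\eta_k\|\to1$ and $\|[x,\eta_k]\|\to0$ for $x\in P=\M_{\varphi}$. By Theorem \ref{thm:finite}, we may change $\eta_k$ by a null sequence and assume that it is a $P$-central unit vector for large $k$. Let $K_k\subset H_k$ be the subspace in Theorem \ref{thm:structure}. If $\M$ is not of type III$_1$, then $\eta_k\in K_k$ for large $k$. If it is, then $\dist(\eta_k,K_k)\to0$ by Proposition \ref{prop:equi} and Lemma \ref{lem:semi} (1). Let $\zeta_k$ be the projection of $\eta_k$ onto $K_k$, and apply Theorem \ref{thm:structure}.
\end{proof}

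\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal X$ be the Banach space of bounded sequences $(\alpha_k)_k$, $\alpha_k\in H_k$, modulo null sequences. By (\ref{eq:def}), the map $x\xi_{\varphi}y\mapsto(x\eta_ky)_k$ extends to a linear bimodular isometry $\iota\colon L^2(\M)\to\mathcal X$ such that
\[\lim_{k\to\infty}\ip{\iota(\alpha)_k}{\iota(\beta)_k}=\ip{\alpha}{\beta},\qquad\alpha,\beta\in L^2(\M).\]
Let $\varphi_0$ be admissible. The vectors $\iota(\xi_{\varphi_0})_k$ satisfy (\ref{eq:def}) for $\varphi_0$. Apply Theorem \ref{thm:precise} to them, and let $H_k'$ be the range of $W_k$. The vectors $\alpha$ with $\dist(\iota(\alpha)_k,H_k')\to0$ form a closed sub-bimodule of $L^2(\M)$. It contains $\xi_{\varphi_0}$, and hence also $\xi_{\varphi}$.
\end{proof}

\section{Automorphisms and Flows on Ultraproducts}\label{sec:flows}
\subsection{Uniqueness of the Modular Flow}
\begin{theorem}\label{thm:flow}
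Let $\varphi\in\Snf(\M)$.
\begin{itemize}
\item[{\rm(1)}] Let $\theta_k\in{\rm Aut}(\M)$ satisfy $\theta_k(x)\to x$ $\sigma$-weakly for every $x\in\M$. Then for all large $k$ one has $\theta_k=\Ad(u_k)\circ\sigma_{t_k}^{\varphi}$, where $u_k\in\U(\M)$, $u_k\to1$ strongly, and $t_k\to0$.
\item[{\rm(2)}] Let $\alpha$ be a flow on $\M$. Then there are $c\in\mathbb R$ and a strongly continuous family of unitaries $(u_t)_{t\in\mathbb R}$ in $\M$ such that
\begin{equation}\label{eq:cocycle}
\alpha_t=\Ad(u_t)\circ\sigma_{ct}^{\varphi},\qquad u_{t+t'}=u_t\sigma_{ct}^{\varphi}(u_{t'}).
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
By Connes' cocycle theorem we may assume that $\varphi$ is admissible. Write $\sigma=\sigma^{\varphi}$.

(1) The bimodules $H_k={}_{\theta_k}L^2(\M)$ and the vectors $\eta_k=\xi_{\varphi}$ satisfy (\ref{eq:def}). Apply Theorem \ref{thm:precise}. Since $H_k$ is irreducible, $W_k$ is onto for large $k$. Every closed $V^{(k)}$-invariant subspace of $K_k$ gives a sub-bimodule. So $K_k=\mathbb C$ and $V^{(k)}_s=e^{ist_k}$ for some $t_k\in\mathbb R$.

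Now $W_k$ is a unitary on $L^2(\M)$ commuting with the right action. Hence it is a unitary $u_k\in\M$, and $\theta_k(x)u_k=u_k\sigma_{t_k}(x)$. Since $\|\xi_{\varphi}-\zeta_ku_k\xi_{\varphi}\|\to0$ with $\zeta_k\in\mathbb C$, we can adjust phases so that $u_k\to1$ strongly. Then $\sigma_{t_k}(x)\to x$ $\sigma$-weakly for all $x$, and so $e^{ist_k}\to1$ for all $s\in\Gamma$. In type III$_1$ this gives $t_k\to0$, by L\'evy's continuity theorem. In the other cases it gives $t_k\to0$ after subtracting periods of $\sigma$.

(2) Let $Z=\{t;\ \sigma_t={\rm id}\}$. If $\sigma_t$ is inner, then $t\in Z$, because $\M_{\varphi}'\cap\M=\mathbb C$. So $\sigma$ embeds $\mathbb R/Z$ into ${\rm Out}(\M)$. By (1), the class of $\alpha_t$ lies in the image of this embedding for all small $t$, and hence for all $t$. By (1) again, the resulting homomorphism $\mathbb R\to\mathbb R/Z$ is continuous. It is therefore of the form $t\mapsto ct+Z$.

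Consider the metrizable topological group
\[G=\{(u,t)\in\U(\M)\times\mathbb R;\ \alpha_t=\Ad(u)\circ\sigma_{ct}\},\quad(u,t)(u',t')=(u\sigma_{ct}(u'),t+t').\]
The projection $G\to\mathbb R$ is onto, and its kernel is the central subgroup $\mathbb T$. It is open, since by (1) every null sequence in $\mathbb R$ lifts to a sequence converging to $(1,0)$. Thus $G/\mathbb T\cong\mathbb R$, and $G$ is locally compact. The commutator defines a continuous alternating bicharacter of $\mathbb R$, which is trivial. So $G$ is abelian. Extend the identity character of $\mathbb T$ to a continuous character of $G$. Its kernel is mapped isomorphically and homeomorphically onto $\mathbb R$, and the inverse map is the required $t\mapsto(u_t,t)$.
\end{proof}

In particular, a connected metrizable group can act continuously on $R^{\omega}$, or on a matrix ultraproduct, only by inner automorphisms. We also obtain the converse of \cite[Theorem 4.1]{AH} for ultrapowers.

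\begin{corollary}\label{cor:converse}
Let $M$ be a $\sigma$-finite factor of type {\rm II}$_1$ or {\rm III}$_\lambda$ $(0<\lambda\le1)$, let $\varphi\in\Snf(M)$, and let $\alpha$ be a flow on $M$. Then $t\mapsto\alpha_t^{\omega}$ is continuous on $M^{\omega}$ if and only if {\rm(\ref{eq:cocycle})} holds for some $c\in\mathbb R$ and some strongly continuous family of unitaries $u_t\in M$.
\end{corollary}
\begin{proof}
Sufficiency follows from \cite[Theorem 4.1]{AH}. Conversely, Theorem \ref{thm:flow} gives $c$ and a continuous cocycle $(u_t)$ in $M^{\omega}$ with $\beta_t^{\omega}=\Ad(u_t)$, where $\beta_t=\alpha_t\circ\sigma_{-ct}^{\varphi}$. Let $E\colon M^{\omega}\to M$ be the canonical normal expectation. Then $\beta_t(x)E(u_t)=E(u_t)x$ for $x\in M$. For small $t$ we have $E(u_t)\ne0$, so $E(u_t)$ is a multiple of a unitary $w_t\in M$ implementing $\beta_t$. Then $\Ad(w_t)=\beta_t^{\omega}=\Ad(u_t)$ on the factor $M^{\omega}$, whence $u_t\in\mathbb Tw_t\subset M$. By the cocycle identity, $u_t\in M$ for all $t$.
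\end{proof}

\subsection{Completely Positive Maps}
\begin{corollary}\label{cor:ucp}
Let $\varphi$ be admissible. Let $\Phi_k\colon\M\to\M$ be normal unital completely positive maps with $\Phi_k(x)\to x$ $\sigma$-weakly for every $x\in\M$. Then there are probability measures $\mu_k$ on $\mathbb R$ such that
\[\lim_{k\to\infty}\ \sup_{\|x\|\le1}\Big\|\Delta_{\varphi}^{\frac14}\Big(\Phi_k(x)-\int_{\mathbb R}\sigma_t^{\varphi}(x)\,d\mu_k(t)\Big)\xi_{\varphi}\Big\|=0.\]
In particular, if $\M$ is of type {\rm II}$_1$, then $\sup_{\|x\|\le1}\|\Phi_k(x)-x\|_2\to0$.
\end{corollary}
\begin{proof}
The Stinespring bimodule of $\Phi_k$ contains a unit vector $\eta_k$ with $\ip{x\eta_ky}{\eta_k}=\ip{\Phi_k(x)\xi_{\varphi}y}{\xi_{\varphi}}$. Apply Theorem \ref{thm:precise}. For large $k$ we may normalize $\zeta_k$. Put $\mu_k=\mu_{\zeta_k}$ and $\varepsilon_k=\|\eta_k-W_k(\zeta_k\otimes\xi_{\varphi})\|$. Let $\|x\|\le1$ and $z=\Phi_k(x)-\int\sigma_t^{\varphi}(x)\,d\mu_k(t)$. By (\ref{eq:coef}), $|\ip{z\xi_{\varphi}y}{\xi_{\varphi}}|\le2\varepsilon_k\|y\|$ for all $y\in\M$. Taking $y=z^*$, we get
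\[\|\Delta_{\varphi}^{\frac14}z\xi_{\varphi}\|^2=\ip{z\xi_{\varphi}z^*}{\xi_{\varphi}}\le4\varepsilon_k.\qedhere\]
\end{proof}

\begin{remark}
Sequences cannot be replaced by nets. If $\M$ is of type II$_1$, the expectations onto its separable subalgebras converge to the identity pointwise, but not uniformly on the unit ball. Factoriality cannot be dropped either. By Maharam's theorem, $L^{\infty}([0,1])^{\omega}$ has $L^{\infty}(\mathbb T)$ as a tensor factor, and so it carries nontrivial flows.
\end{remark}

\end{document}
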